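\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx,enumitem}
\usepackage{algorithm,algpseudocode,tcolorbox,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cls}{\mathcal{C}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Instance-Optimal Euclidean Spanners by Local Refinement in Tubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $(1+\eps)$-spanner of a finite set $X\subseteq\R^d$ is a graph on $X$ that preserves all distances up to a factor $1+\eps$. Classical constructions are close to optimal on the worst point sets, yet can be far from optimal on a given one. Le, Solomon, Than, T\'oth and Zhang (FOCS 2024) asked for a polynomial-time algorithm that outputs a $(1+c\eps)$-spanner costing at most $\kappa$ times the best $(1+\eps)$-spanner of the input, with $c$ and $\kappa$ depending only on $d$. They obtained $c=2^{\mathcal O(\log^*(d/\eps))}$. We resolve this question, and show that $c$ can be any constant larger than $1$. For every $\eta\in(0,1]$, we compute a $(1+(1+\eta)\eps)$-spanner whose number of edges and total length are both within a factor $(d/\eta)^{\mathcal O(d)}$ of the respective optima for stretch $1+\eps$. The running time is polynomial in $|X|$ and independent of $\eps$. The algorithm refines its graph inside a thin tube around a pair only when that pair requires it. As a consequence, on every point set we obtain a constant-factor approximation with no loss in stretch for most values of $\log(1/\eps)$.
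\end{abstract}

\section{Introduction}
Replacing a continuous geometry by a graph is a basic step in network design, geometric optimization and manifold learning. The graph should have accurate shortest paths, and it should be cheap. For a finite set $X\subseteq\R^d$, accuracy is measured by \emph{stretch}. A graph $H$ on $X$, with edges weighted by Euclidean length, is a \emph{$(1+\eps)$-spanner} if $d_H(s,t)\le(1+\eps)|s-t|$ for all $s,t\in X$. Its cost is either its number of edges or its total length.

The worst case is well understood. The greedy spanner has $\mathcal O_d(\eps^{1-d}|X|)$ edges, its length exceeds that of a minimum spanning tree by a factor $\mathcal O_d(\eps^{-d}\log(1/\eps))$, and these bounds are tight up to the logarithm \cite{LS19}. They say little about a particular input. On some planar sets the greedy spanner has $\Omega(\eps^{-1/2})$ times more edges than necessary, even if its parameter $\eps$ is multiplied by a constant \cite{LST24}.

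We therefore compare with the optimum of the given instance. We identify a graph with its edge set and write
\begin{equation}\label{eq:opt}
\OPT_f(\eps):=\min\{\cost_f(E): E\text{ is a $(1+\eps)$-spanner of }X\},
\qquad
\cost_f(E):=\sum_{e\in E}f(|e|),
\end{equation}
where $f(r)=1$ counts edges and $f(r)=r$ measures length. Exact minimization is NP-hard for both costs \cite{KK06,CC13}. Following \cite{LST24}, an algorithm is \emph{$(c,\kappa)$-instance optimal} if it always returns a $(1+c\eps)$-spanner of cost at most $\kappa\OPT_f(\eps)$. That paper achieves $c=2^{\mathcal O(\log^*(d/\eps))}$ with $\kappa=\mathcal O(1)$, and leaves the following question open.

\begin{tcolorbox}
\centering\itshape
Is there a polynomial-time $(c,\kappa)$-instance optimal spanner algorithm in which neither $c$ nor $\kappa$ depends on $\eps$? If there is, how close to $1$ can $c$ be?
\end{tcolorbox}

We show that such an algorithm exists for every $c>1$. The design resembles an idea that McPherson and Maggioni \cite{MM26} use to compute Fr\'echet means on unknown manifolds. A nearly shortest path is trapped in a thin tube around the geodesic, so a graph needs refinement only in the tube of the current query, and only at the resolution that this query needs. We treat the pairs of $X$ as queries, in order of length. When a pair is badly served, we insert a fine local graph in its tube. The optimal spanner must cross the same tube, and this pays for the refinement. One obstacle remains: near the two tips of a tube, no fixed resolution is fine enough. We handle the tips beforehand, by a linear program.

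\subsection{Contributions and Outline}
Our main contribution is the following.

\begin{enumerate}[leftmargin=0.5cm]
\item[] (\textbf{Instance optimality with arbitrarily small slack}) For all $\eps\in(0,1)$ and $\eta\in(0,1]$, a deterministic algorithm computes a $(1+(1+\eta)\eps)$-spanner $H$ with
\begin{equation}\label{eq:main}
\cost_f(H)\le(d/\eta)^{\mathcal O(d)}\,\OPT_f(\eps)
\end{equation}
for both costs at once. Theorem~\ref{thm:informal} describes the algorithm informally and Theorem~\ref{thm:main} is the formal statement.
\end{enumerate}

\noindent Two further results come with it.

\begin{enumerate}[leftmargin=0.5cm]
\item[] (\textbf{No slack for most $\eps$}) The authors of \cite{LST24} also ask for $c=1$ and $\kappa=\mathcal O_d(1)$. We obtain this on every point set outside an $\eta$-fraction of the values of $\log(1/\eps)$; see Corollary~\ref{cor:most}. The case of every $\eps$ remains open.

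\item[] (\textbf{A laminar model of the tips}) The tip of a tube is a paraboloid, and it meets $X$ at many scales. Up to an arbitrarily small widening, we replace each tip by a bounded number of sets from one laminar family. This turns a set cover problem into one that Dilworth's theorem solves. See Section~\ref{sec:pinned}.
\end{enumerate}

\paragraph{Outline of Paper.} Section~\ref{sec:formulation} defines the local graphs, presents the algorithm and reviews earlier work. Section~\ref{sec:guarantee} contains the analysis: Section~\ref{sec:tubes} treats the geometry of tubes, Sections~\ref{sec:pinned} and~\ref{sec:free} bound the cost of the two phases, and Section~\ref{sec:final} combines them. The longer proofs are in the appendices.

\section{Problem Formulation and Our Algorithmic Approach}\label{sec:formulation}

\subsection{Tubes, Classes, and Certificates}\label{sec:defs}
Let $d\ge2$ and $n:=|X|\ge2$. Set $\gamma:=\eta/1000$. Until Section~\ref{sec:final} we assume $\eps\le\gamma^{10}$.

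Given a unit vector $\theta$, write $v\in\R^d$ as $v=\tau\theta+y$ with $y\perp\theta$. We call $\tau$ the \emph{height} of $v$, and define
\begin{equation}\label{eq:phi}
\varphi_\theta(v):=|v|-\tau,
\qquad
\|v\|_\theta:=\sqrt{\tau^2+|y|^2/\eps}\ \ge|v|.
\end{equation}
The first quantity is the length wasted by a step $v$ when travelling in direction $\theta$. The second is a Euclidean norm whose balls are tubes of aspect ratio $\sqrt\eps$.

Orient each pair of $X$ arbitrarily, and write $\ell:=|t-s|$ for the length of the pair $(s,t)$ under discussion. Among the directions $(t-s)/\ell$, choose a maximal set $\Theta$ with mutual distances greater than $\sqrt\eps$. The \emph{frame} of $(s,t)$ is $(L,\theta)$, where $L$ is the power of two with $L\le\ell<2L$, and $\theta$ is a fixed element of $\Theta$ within $\sqrt\eps$ of $(t-s)/\ell$.

For each frame, tile $\R^d$ by \emph{cells}, which are cubes of side $\gamma^{10}L/\sqrt d$ for the Euclidean structure $\|\cdot\|_\theta$. Two pairs belong to the same \emph{class} if they have the same frame, their first points share a cell, and their second points share a cell. In each class $\cls$ fix a reference pair $(s_0,t_0)$.

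From each cell that meets $\{x\in X:\|x-s_0\|_\theta\le\gamma^{-5}L\}$, pick one point of this set. These points form the \emph{net} $V_\cls$, and the complete graph on $V_\cls$ is the \emph{patch} of $\cls$. Note that $|V_\cls|\le(d/\gamma)^{\mathcal O(d)}$.

The depths of a point behind the two tips, and the corresponding tip regions, are
\[
D^-(x):=\frac{\ip{x-s_0}{\theta}}{L},\qquad
D^+(x):=\frac{\ip{t_0-x}{\theta}}{L},\qquad
X^\pm:=\{x\in X:D^\pm(x)<\gamma^6\}.
\]
For $(s,t)\in\cls$ we have $|D^-(s)|,|D^+(t)|\le\gamma^{10}$. Moreover, $D^-+D^+$ is a constant that is at least $1-\eps/2$.

\begin{definition}\label{def:free}
A pair $(s,t)$ is \emph{free} if there are $p,q\in X$, called its \emph{anchors}, with
\[
D^-(p),\,D^+(q)\in[\gamma^6,\gamma]
\qquad\text{and}\qquad
|s-p|+|p-q|+|q-t|\le(1+\eps)\ell .
\]
Otherwise it is \emph{pinned}.
\end{definition}

A \emph{polygon} is a finite sequence of points of $X$. The segments joining consecutive points are its \emph{links}.

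\begin{definition}\label{def:cert}
A \emph{certificate} for $(s,t)$ in a graph $H$ is a polygon from $s$ to $t$, of length at most $(1+(1+50\gamma)\eps)\ell$, whose links outside $H$ have total length at most $50\gamma\ell$.
\end{definition}

\subsection{Local Refinement and the Treatment of Pinned Pairs}\label{sec:algo}
A free pair can move from its endpoints to its anchors, where there is enough room to switch to nearby net points. The patch of its class therefore certifies it. Algorithm~\ref{alg:main} inserts this patch only if the current graph fails on the pair.

\begin{algorithm}[ht]
\caption{Spanner by Local Refinement}\label{alg:main}
\begin{algorithmic}
\Require Point set $X$, parameters $\eps$ and $\eta$.
\State \textbf{Bridge Pinned Pairs:} $H\gets\bigcup_\cls S_\cls$, with $S_\cls$ from Algorithm~\ref{alg:bridge}.
\For{each pair $(s,t)$, in nondecreasing order of length}
\If{$d_H(s,t)>(1+(1+\eta)\eps)|s-t|$}
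\State \textbf{Refine in the Tube:} add to $H$ the patch of the class of $(s,t)$.
\EndIf
\EndFor
\State \Return $H$.
\end{algorithmic}
\end{algorithm}

A pinned pair needs a long edge that ends inside one of its tips, and the choice of that endpoint matters. Lemma~\ref{lem:options} below provides short lists $\mathcal O^-(s)$ and $\mathcal O^+(t)$ of subsets of $X^-$ and $X^+$, which we call \emph{options}. We add to both lists the singletons $\{q\}$ with $q\in V_\cls$.

\begin{definition}\label{def:pattern}
Let $(s,t)\in\cls$ be pinned, and let $A$ and $B$ belong to the two enlarged lists. A \emph{pattern} for $(s,t)$ is one of the following.
\begin{enumerate}[label=(\roman*)]
\item The rectangle $A\times B$, provided that $(s,z,w,t)$ is a certificate in the graph $\{zw\}$ for all $z\in A$ and $w\in B$.
\item The two rectangles $A\times\{q\}$ and $\{q\}\times B$, where $q\in V_\cls$, provided that $(s,z,q,w,t)$ is a certificate in the graph $\{zq,qw\}$ for all $z\in A$ and $w\in B$.
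\end{enumerate}
A subset of $X\times X$ \emph{realizes} a pattern if it meets each rectangle of the pattern.
\end{definition}

A set that realizes a pattern for $(s,t)$, viewed as an undirected graph with loops deleted, contains a certificate for $(s,t)$.

\begin{algorithm}[ht]
\caption{Bridging the Pinned Pairs of a Class $\cls$}\label{alg:bridge}
\begin{algorithmic}
\State \textbf{List Patterns:} find all patterns $P$ of all pinned pairs $(s,t)\in\cls$.
\State \textbf{Solve the Relaxation:} minimize $\sum_{z,w}x_{zw}$ over $x,\lambda\ge0$, subject to
\[
\sum_P\lambda_{st,P}\ge1\ \text{ for each pinned }(s,t),
\qquad
\sum_{(z,w)\in R}x_{zw}\ge\lambda_{st,P}\ \text{ for each rectangle $R$ of $P$}.
\]
\State \textbf{Select:} for each pinned $(s,t)$, keep one pattern that maximizes $\lambda_{st,P}$.
\State \textbf{Pierce:} by Lemma~\ref{lem:pierce}, find a smallest set $S_\cls$ that meets every rectangle kept.
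\State \Return $S_\cls$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[\textbf{Informal}]\label{thm:informal}
For fixed $d$ and $\eta$, Algorithm~\ref{alg:main} runs in polynomial time and returns a $(1+(1+\eta)\eps)$-spanner. Each of its two phases costs at most a constant times any $(1+\eps)$-spanner of $X$, both in number of edges and in length.
\end{theorem}

\subsection{Related Work}

\paragraph{Worst-case bounds for spanners.}
The greedy spanner is due to \cite{ADD93}, and \cite{NS07} surveys the classical constructions. Filtser and Solomon \cite{FS20} and Le and Solomon \cite{LS19} show that it is nearly optimal in the worst case. We use one consequence of the bounds in \cite{LS19}, in the form recorded in \cite{LST24}. For $\eps\in(0,1)$, the greedy $(1+\eps)$-spanner $G_\eps$ and a minimum spanning tree $T$ satisfy
\begin{equation}\label{eq:greedy}
\cost_f(G_\eps)\le(d/\eps)^{\mathcal O(d)}\cost_f(T)
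\qquad\text{for } f(r)=1\text{ and } f(r)=r .
\end{equation}
Worst-case bounds with Steiner points appear in \cite{BT22,BKM26,FKT26}. Neither our spanner nor the optimum in \eqref{eq:opt} uses Steiner points.

\paragraph{Instance-optimal spanners.}
The closest work, and to our knowledge the best previous result, is \cite{LST24}. For every integer $k\ge1$ it achieves
\[
c=2^{\mathcal O(k)},\qquad \kappa=\mathcal O\bigl(\log^{(k)}(1/\eps)+\log^{(k-1)}d\bigr)
\]
in time $\eps^{-\mathcal O(d)}n\log^2n$, where $\log^{(k)}$ is the iterated logarithm. At every point of this tradeoff, $c$ or $\kappa$ is unbounded as $\eps\to0$. We take three ideas from that paper: adding a helper edge inside the ellipsoid of a pair, separating pairs according to whether a helper exists, and charging fractionally to the paths of an optimal spanner. In place of repeated pruning, we use the laminar model of the tips and a covering argument that works across all scales at once. Their algorithm keeps two advantages. Its ratio $\kappa$ can be made independent of $d$, and its running time is nearly linear for fixed $\eps$.

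\paragraph{Refining graphs in tubes.}
McPherson and Maggioni \cite{MM26} show that graph distortion of order $\alpha^2$ confines shortest paths to a tube of relative radius $\alpha$. They sample only in that tube, and absorb the resulting error in a contracting recursion. Our loop has the same structure, with Lemma~\ref{lem:contract} as the recursion. Their goal is a convergence rate, and they do not study spanners or compare with an optimal graph. We use none of their theorems directly. In Euclidean space, the confinement of short paths to an ellipsoid is classical; see, e.g., \cite{BT22}.

\paragraph{Piercing rectangles.}
For general axis-parallel rectangles, piercing can be approximated within a doubly logarithmic factor \cite{AES10}. When rectangles meet only by crossing, their intersection graph is a comparability graph. This is a known tool \cite{LNO04,CC09}, and Lemma~\ref{lem:pierce} is an instance of it. Using a linear program to choose among boundedly many alternatives goes back at least to \cite{GIK02}. The shifted grids in Appendix~\ref{app:options} are the usual one-third trick \cite{Cha98,Mei03}.

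\section{Approximation Guarantee}\label{sec:guarantee}

\begin{table}[ht]
\centering\footnotesize
\begin{tabularx}{\textwidth}{@{}lX@{}}
\toprule
\textbf{Symbol}&\textbf{Meaning}\\
\midrule
$\eta,\ \gamma$ & Permitted slack, and the working precision $\gamma=\eta/1000$.\\
$\ell,\ (L,\theta)$ & Length and frame of a pair, with $L\le\ell<2L$.\\
$\varphi_\theta,\ \|\cdot\|_\theta$ & Wasted length and tube norm; see \eqref{eq:phi}.\\
$V_\cls,\ S_\cls$ & Net of a class, and the edges that bridge its pinned pairs.\\
$D^\pm,\ X^\pm$ & Depths behind the two tips, and the tip regions.\\
$E^*$ & An arbitrary $(1+\eps)$-spanner, used only in the analysis.\\
$N$ & The bound $(d/\gamma)^{Cd}$, for a sufficiently large absolute constant $C$.\\
\bottomrule
\end{tabularx}
\caption{Notation for the analysis.}
\end{table}

The analysis has three parts. We first show that certificates imply the required stretch. We then charge the bridges to long edges of $E^*$. Finally, we charge the patches to disjoint portions of $E^*$.

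\subsection{Assumptions}
\begin{assumption}[\textbf{Parameters and Costs}]\label{ass}
We have $0<\gamma\le10^{-3}$ and $0<\eps\le\gamma^{10}$. The function $f\colon(0,\infty)\to(0,\infty)$ is nondecreasing, and $f(r)/r$ is nonincreasing.
\end{assumption}

Both costs in \eqref{eq:opt} are of this kind. Assumption~\ref{ass} is in force through Section~\ref{sec:free}, and in the appendices. Running times refer to a real RAM with square roots, floors and logarithms.

\subsection{Tube Containment and Certificates}\label{sec:tubes}
We begin with two geometric lemmas, which are proved in Appendix~\ref{app:geometry}.

\begin{lemma}\label{lem:phi}
Let $\theta$ be a unit vector and $v=\tau\theta+y$ with $y\perp\theta$.
\begin{enumerate}[label=(\alph*)]
\item The function $\varphi_\theta$ is nonnegative, subadditive and positively homogeneous. We have $|y|^2\le2|v|\varphi_\theta(v)$, and $\varphi_\theta(v)=\frac12|v|\,\bigl|v/|v|-\theta\bigr|^2$ if $v\neq0$. The length of a polygon from $s$ to $t$ equals $\ip{t-s}{\theta}$ plus the sum of $\varphi_\theta$ over its links.
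\item For $b>0$, we have $\varphi_\theta(v)\le b$ if and only if $|y|^2\le2b(\tau+b/2)$. The same holds with both inequalities strict.
\item If $\tau>0$ and $\|v'-v\|_\theta\le2\gamma\tau$, then $\varphi_\theta(v')\le(1+5\gamma)\varphi_\theta(v)+\gamma\eps\tau$.
\item If a unit vector $\theta'$ is within $2\sqrt{\eps/\gamma}$ of $\theta$ or of $-\theta$, then $\|v\|_{\theta'}\le\gamma^{-1}\|v\|_\theta$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:tube}
Let $(s,t)$ have frame $(L,\theta)$, and let $P$ be a polygon from $s$ to $t$ of length at most $(1+\eps)\ell$.
\begin{enumerate}[label=(\alph*)]
\item \textup{(\textbf{Containment})} The sum of $\varphi_\theta$ over the links of $P$ is at most $\frac32\eps\ell$. If a point $x$ precedes a point $x'$ along $P$, then
\[
\varphi_\theta(x'-x)\le3\eps L,\qquad \ip{x'-x}{\theta}\ge-3\eps L,\qquad \|x'-x\|_\theta\le6L .
\]
\item \textup{(\textbf{Snapping})} Move the vertices of $P$. Consider any set of links of positive height such that each endpoint of each link moves by at most $\gamma$ times the height of that link, in the norm $\|\cdot\|_\theta$. The sum of $\varphi_\theta$ over these links increases by at most $9\gamma\eps\ell$.
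\end{enumerate}
\end{lemma}

A certificate may use links that are missing from $H$. They are short, so their error is damped.

\begin{lemma}\label{lem:contract}
Suppose that $d_H(p,q)\le(1+2\eps)|p-q|$ for all pairs shorter than $\ell$, and that $(s,t)$ has a certificate in $H$. Then $d_H(s,t)\le(1+(1+\eta)\eps)\ell$.
\end{lemma}
\begin{proof}
Each missing link has length at most $50\gamma\ell<\ell$. Replacing all of them by shortest paths in $H$ adds at most $2\eps\cdot50\gamma\ell$. The resulting walk has length at most $(1+(1+150\gamma)\eps)\ell$.
\end{proof}

\begin{lemma}\label{lem:free}
Let $(s,t)$ be free, with anchors $p,q$. If $H$ contains a complete graph with vertices $p',q'$ such that $\|p'-p\|_\theta,\|q'-q\|_\theta\le\gamma^9L$, then $(s,t)$ has a certificate in $H$. In particular, this holds if $H$ contains the patch of the class of $(s,t)$.
\end{lemma}
\begin{proof}
Each link of $(s,p,q,t)$ has height at least $\gamma^6L/2$. In particular $p'\ne q'$. By Lemma~\ref{lem:tube}(b), the polygon $(s,p',q',t)$ is longer by at most $9\gamma\eps\ell$. Also $|p'-s|\le(\gamma+\gamma^{10}+3\eps+\gamma^9)L\le2\gamma L$, and likewise $|t-q'|\le2\gamma L$. Hence $(s,p',q',t)$ is a certificate.

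For the last statement, Lemma~\ref{lem:tube}(a) places $p$ and $q$ within $7L$ of $s_0$ in the tube norm. Their cells therefore contain net points, and cells have diameter $\gamma^{10}L$.
\end{proof}

\subsection{Pinned Pairs and Laminar Piercing}\label{sec:pinned}
A family of sets is \emph{laminar} if any two of its members are nested or disjoint. The next lemma says that an endpoint $a$ inside a tip can be traded for a bounded set $F^-(a)$ of substitutes, which does not depend on the pair that uses $a$. Each pair finds a suitable substitute in one of boundedly many options. The proof is in Appendix~\ref{app:options}.

\begin{lemma}\label{lem:options}
For each class $\cls$ there are
\begin{itemize}
\item a laminar family $\mathcal L^-$ of subsets of $X$ that contains all singletons,
\item for each $(s,t)\in\cls$, a list $\mathcal O^-(s)\subseteq\mathcal L^-$ of at most $N$ nonempty subsets of $X^-$,
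\item for each $a\in X^-$, a set $F^-(a)\subseteq X^-$ of at most $N$ points,
\end{itemize}
with the following property. If $(s,t)\in\cls$, $a\in X^-$ and $\varphi_\theta(a-s)\le3\eps L$, then some $A\in\mathcal O^-(s)$ meets $F^-(a)$ and satisfies
\begin{equation}\label{eq:option}
\varphi_\theta(z-s)\le\varphi_\theta(a-s)+5\gamma\eps L\qquad\text{for all }z\in A .
\end{equation}
The lists can be computed in time $(Nn)^{\mathcal O(1)}$. Symmetrically, there are $\mathcal L^+$, $\mathcal O^+(t)$ and $F^+(b)$ for $b\in X^+$, with $\varphi_\theta(t-\,\cdot\,)$ in place of $\varphi_\theta(\,\cdot\,-s)$.
\end{lemma}

Every rectangle of every pattern in $\cls$ is thus the product of a member of $\mathcal L^-$ and a member of $\mathcal L^+$. For such rectangles, piercing has no integrality gap.

\begin{lemma}\label{lem:pierce}
Let $\mathcal R$ be a finite family of nonempty rectangles $A\times B$ with $A\in\mathcal L^-$ and $B\in\mathcal L^+$. A smallest set $S$ meeting all of them can be found in polynomial time. If a nonnegative measure on $X\times X$ gives mass at least $1$ to each rectangle, then $|S|$ is at most its total mass.
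\end{lemma}
\begin{proof}
Delete repetitions, and delete every rectangle that strictly contains another. On the rest, define a partial order by $A\times B\preceq A'\times B'$ if $A\subseteq A'$ and $B\supseteq B'$.

Suppose two of these rectangles intersect. By laminarity their first factors are nested, and so are their second factors. Neither rectangle contains the other, so the two inclusions are opposite, and the rectangles are comparable. Hence an antichain consists of disjoint rectangles.

Let $k$ be the largest size of an antichain. Then $k$ is at most the total mass, and at most the size of any piercing set. By Dilworth's theorem \cite{Dil50} the order splits into $k$ chains, which can be found by bipartite matching \cite{Ful56}. Each chain is pierced by one pair, taken from its smallest first factor and its smallest second factor.
\end{proof}

Fix a $(1+\eps)$-spanner $E^*$. For each pair fix a simple path $\pi_{st}$ in $E^*$ from $s$ to $t$ of length at most $(1+\eps)\ell$. Let $E^*_\cls$ be the set of oriented edges of height at least $\gamma L/2$ that are traversed by $\pi_{st}$ for some $(s,t)\in\cls$. The following lemma is proved in Appendix~\ref{app:patterns}.

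\begin{lemma}\label{lem:patterns}
Put $F^\pm(x):=\emptyset$ for $x\notin X^\pm$. The set
\[
S^*_\cls:=\bigcup_{(a,b)\in E^*_\cls}\bigl(F^-(a)\cup V_\cls\bigr)\times\bigl(F^+(b)\cup V_\cls\bigr)
\]
realizes a pattern for every pinned pair of $\cls$.
\end{lemma}

\begin{proposition}\label{prop:pinned}
Every pinned pair has a certificate in $S:=\bigcup_\cls S_\cls$, and $\cost_f(S)\le N^{\mathcal O(1)}\cost_f(E^*)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:patterns}, the linear program of Algorithm~\ref{alg:bridge} is feasible, with value at most $|S^*_\cls|\le4N^2|E^*_\cls|$. A pair has at most $8N^3$ patterns, so each rectangle kept has $x$-mass at least $1/(8N^3)$. Lemma~\ref{lem:pierce} gives $|S_\cls|\le32N^5|E^*_\cls|$. By construction, $S_\cls$ realizes a pattern for every pinned pair of $\cls$.

Each edge of $S_\cls$ is a link of a certificate, so its length is at most $3L$. Each $e\in E^*_\cls$ has $|e|\ge\gamma L/2$, whence $f(3L)\le(6/\gamma)f(|e|)$. It remains to show that an oriented edge $e=(a,b)$ lies in $E^*_\cls$ for at most $N^{\mathcal O(1)}$ classes.

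The inequalities $\gamma L/2\le|e|\le3L$ leave $\mathcal O(\log(1/\gamma))$ values of $L$. Since $\varphi_\theta(b-a)\le3\eps L$, Lemma~\ref{lem:phi}(a) places $\theta$ within $\sqrt{12\eps/\gamma}$ of the direction of $e$. As $\Theta$ is $\sqrt\eps$-separated, this leaves $\gamma^{-\mathcal O(d)}$ values of $\theta$. Finally, $s$ and $t$ are within $6L$ of $a$ in the tube norm, which leaves $(d/\gamma)^{\mathcal O(d)}$ choices for their cells.
\end{proof}

\subsection{Free Pairs and the Cost of Refinement}\label{sec:free}
Say that a pair \emph{triggers} if Algorithm~\ref{alg:main} adds a patch while processing it.

\begin{lemma}\label{lem:stretch}
Once a pair $(s,t)$ has been processed, $d_H(s,t)\le(1+(1+\eta)\eps)\ell$. A pair that triggers is free, and has no certificate in the graph present just before its patch is added.
\end{lemma}
\begin{proof}
We use induction on the order of processing. Since $\eta\le1$, all shorter pairs have stretch at most $1+2\eps$. By Lemma~\ref{lem:contract}, a pair with a certificate does not trigger. Hence a triggering pair is free, by Proposition~\ref{prop:pinned}. Its patch gives it a certificate by Lemma~\ref{lem:free}, and Lemma~\ref{lem:contract} gives the bound.
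\end{proof}

One edge of $E^*$ may lie in the tubes of pairs of many different lengths. The next lemma shows that each refinement nevertheless finds a new part of $E^*$ to pay for it. The reason is that, if nearly all of $\pi_{st}$ had been used before, then earlier patches would join up into a certificate. We regard $E^*$ as a disjoint union of open segments, equipped with length measure. The proof is in Appendix~\ref{app:claims}.

\begin{lemma}\label{lem:claims}
There are pairwise disjoint measurable sets $Z_{st}\subseteq\pi_{st}$, one for each triggering pair, such that $Z_{st}$ has length at least $\gamma|s-t|$.
\end{lemma}

\begin{proposition}\label{prop:free}
The patches added by Algorithm~\ref{alg:main} have total cost at most $N^{\mathcal O(1)}\cost_f(E^*)$.
\end{proposition}
\begin{proof}
Give each edge $e\in E^*$ the density $f(|e|)/|e|$, so that the total mass is $\cost_f(E^*)$. Let $(s,t)$ trigger. The edges of $\pi_{st}$ have length at most $3L$, so their density is at least $f(L)/(3L)$. Thus $Z_{st}$ has mass at least $\gamma f(L)/3$. The patch of $(s,t)$ has at most $N^2$ edges, each of length at most $2\gamma^{-5}L$, so it costs at most $2\gamma^{-5}N^2f(L)$. Now sum over the disjoint sets $Z_{st}$.
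\end{proof}

\subsection{Main Guarantee}\label{sec:final}

\begin{theorem}\label{thm:main}
Let $d\ge2$, $\eps\in(0,1)$ and $\eta\in(0,1]$, and let $X\subseteq\R^d$ have $n$ points. In time $(d/\eta)^{\mathcal O(d)}n^{\mathcal O(1)}$, a deterministic algorithm computes a $(1+(1+\eta)\eps)$-spanner $H$ of $X$ such that
\[
\cost_f(H)\le(d/\eta)^{\mathcal O(d)}\,\OPT_f(\eps)
\]
for both $f(r)=1$ and $f(r)=r$. The constants hidden in $\mathcal O(\cdot)$ are absolute.
\end{theorem}
\begin{proof}
If $\eps>\gamma^{10}$, return the greedy $(1+\eps)$-spanner. Every spanner is connected, so \eqref{eq:greedy} gives the bound.

If $\eps\le\gamma^{10}$, run Algorithm~\ref{alg:main}. Lemma~\ref{lem:stretch} gives the stretch. The algorithm depends on neither $f$ nor $E^*$, so Propositions~\ref{prop:pinned} and~\ref{prop:free} apply to an optimal spanner for each cost.

There are at most $n^2$ classes. Nets and anchors are found by scanning points and pairs of points. Candidate patterns are tested by trying all $z$ and $w$. Each linear program has $(Nn)^{\mathcal O(1)}$ variables and constraints, with coefficients in $\{0,\pm1\}$. The remaining steps are bipartite matchings and shortest-path computations.
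\end{proof}

We add three comments.

First, taking $\eta=1$ already answers the question in the introduction, with $c=2$ and $\kappa=d^{\mathcal O(d)}$. For fixed $d$, the ratio grows only polynomially in $1/\eta$ as $c$ approaches $1$.

Second, when $\eps\le\gamma^{10}$, the same graph $H$ is competitive for every $f$ in Assumption~\ref{ass}. This includes all positive concave costs on $(0,\infty)$, such as a fixed charge per edge plus a charge per unit length.

Lastly, the slack can be moved from the output to the benchmark. Running the algorithm with $\eps/(1+\eta)$ gives a true $(1+\eps)$-spanner $H_\eps$, whose cost is compared with $\OPT_f(\eps/(1+\eta))$. The optimum cannot jump often, and this gives the following.

\begin{corollary}\label{cor:most}
Fix $X$, one of the two costs, $\eta\in(0,1]$ and $M\ge1$. For all $u\in(0,M]$ outside a set of measure at most $\eta M$, and $\eps=e^{-u}$, the $(1+\eps)$-spanner $H_\eps$ satisfies $\cost_f(H_\eps)\le(d/\eta)^{\mathcal O(d)}\OPT_f(\eps)$.
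\end{corollary}
\begin{proof}
Let $T$ be a minimum spanning tree, and put $g(u):=\ln\bigl(\OPT_f(e^{-u})/\cost_f(T)\bigr)$. The function $g$ is nondecreasing, and \eqref{eq:greedy} gives $0\le g(u)\le C_0d(\ln d+u)$ for an absolute constant $C_0$. With $h:=\ln(1+\eta)\le\eta$,
\[
\int_0^M\bigl(g(u+h)-g(u)\bigr)\,du\le h\,g(M+h)\le\eta M\,C_0d(\ln d+2).
\]
By Markov's inequality, $g(u+h)-g(u)\le C_0d(\ln d+2)$ outside a set of measure at most $\eta M$. For these $u$ we have $\OPT_f(\eps/(1+\eta))\le d^{\mathcal O(d)}\OPT_f(\eps)$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Conclusion}
In fixed dimension, an arbitrarily small relative increase in $\eps$ is enough to approximate the sparsest and the lightest Euclidean spanner within a constant factor, by a single graph. Away from the endpoints of a pair, a bounded local graph is accurate enough, and refining only on demand keeps the total cost proportional to the optimum. Near the endpoints, the choices reduce to piercing products of laminar sets.

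We have not obtained $c=1$ for every $\eps$, and we do not know whether this is possible in polynomial time. We also do not know whether $c$ and $\kappa$ can both be independent of the dimension, or whether our guarantee can be reached in nearly linear time. Our constants are far too large for computation, and we report no experiments.

\appendix

\section{Tube Geometry Proofs: Lemmas~\ref{lem:phi} and~\ref{lem:tube}}\label{app:geometry}

\begin{proof}[Proof of Lemma~\ref{lem:phi}]
Part (a) follows from the triangle inequality, the identity $|y|^2=(|v|+\tau)\varphi_\theta(v)$, and the fact that heights add along a polygon.

For (b), square the inequality $|v|\le\tau+b$. Conversely, $|y|^2\le2b\tau+b^2$ forces $\tau+b>0$, so the squaring can be reversed. The strict case is identical.

For (c), if $\tau>0$ then
\[
\varphi_\theta(\tau\theta+y)=\frac{|y|^2}{\sqrt{\tau^2+|y|^2}+\tau}\le\frac{|y|^2}{2\tau}.
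\]
The middle expression also shows that $\varphi_\theta(\mu\tau\theta+y)\le\varphi_\theta(v)/\mu$ for $0<\mu\le1$. Write
\[
v'=\bigl((1-4\gamma)\tau\theta+y\bigr)+(\tau'\theta+y'),
\qquad y'\perp\theta .
\]
Then $\tau'\ge2\gamma\tau$ and $|y'|\le2\gamma\sqrt\eps\,\tau$. Subadditivity gives $\varphi_\theta(v')\le\varphi_\theta(v)/(1-4\gamma)+\gamma\eps\tau$, and $1/(1-4\gamma)\le1+5\gamma$.

For (d), we have $|\ip{v}{\theta'}|\le\|v\|_\theta$. The component of $v$ orthogonal to $\theta'$ has length at most $|y|+2|\tau|\sqrt{\eps/\gamma}$. Therefore $\|v\|_{\theta'}\le(2+2/\sqrt\gamma)\|v\|_\theta\le\gamma^{-1}\|v\|_\theta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tube}]
The sum of $\varphi_\theta$ over the links is $(\operatorname{length}(P)-\ell)+\varphi_\theta(t-s)$. This is at most $\eps\ell+\eps\ell/2\le3\eps L$. For $v=x'-x$, subadditivity and homogeneity give $\varphi_\theta(v)\le3\eps L$, and hence $\ip{v}{\theta}\ge-3\eps L$. Since $|v|\le3L$, Lemma~\ref{lem:phi}(a) gives $\|v\|_\theta^2\le9L^2+18L^2$. This proves (a).

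For (b), apply Lemma~\ref{lem:phi}(c) to each link of the set. The heights of these links sum to at most $(1+\eps)\ell$. The increase is thus at most $5\gamma\cdot\frac32\eps\ell+\gamma\eps(1+\eps)\ell\le9\gamma\eps\ell$.
\end{proof}

\section{Laminar Model of the Tips: Proof of Lemma~\ref{lem:options}}\label{app:options}

\begin{proof}
We treat the first tip; the reflection $x\mapsto-x$ gives the second. Represent $x\in\R^d$ by $(\tau_x,y_x)\in\R\times\R^{d-1}$, where $\tau_x=\ip{x}{\theta}/L$ and $y_x$ is the component of $x$ orthogonal to $\theta$, divided by $\sqrt\eps L$. For $o\in\R^d$ and $\alpha>0$, define the paraboloid
\[
\Pi_\alpha(o):=\{p:\tau_p>\tau_o,\ |y_p-y_o|^2\le\alpha(\tau_p-\tau_o)\}.
\]
We call $\tau_p-\tau_o$ the \emph{lead} of $p$ over $o$.

\paragraph{Reduction to paraboloids.}
Let $\beta$ range over the multiples of $\gamma$ in $(0,3+\gamma]$, and put $\alpha:=2\beta\in[2\gamma,7]$. For $(s,t)\in\cls$ define the \emph{apex} $o:=(\tau_s-\eps\beta/2,\ y_s)$. Lemma~\ref{lem:phi}(b), with $b=\beta\eps L$ and with $b=(1+\gamma)\beta\eps L$, gives
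\begin{equation}\label{eq:sandwich}
\varphi_\theta(a-s)<\beta\eps L\ \Longrightarrow\ a\in\Pi_\alpha(o),
\qquad
z\in\Pi_{(1+\gamma)\alpha}(o)\ \Longrightarrow\ \varphi_\theta(z-s)\le(1+\gamma)\beta\eps L .
\end{equation}
Given $a$ as in the lemma, take the least $\beta$ with $\varphi_\theta(a-s)<\beta\eps L$. Then $(1+\gamma)\beta\eps L\le\varphi_\theta(a-s)+5\gamma\eps L$.

It therefore suffices to fix $\beta$, and to construct options for each apex $o$ and sets $F(a)$ with two properties:
\begin{enumerate}[label=(P\arabic*)]
\item every option of $o$ is contained in $X^-\cap\Pi_{(1+\gamma)\alpha}(o)$;
\item if $a\in X^-\cap\Pi_\alpha(o)$, then some option of $o$ meets $F(a)$.
\end{enumerate}
We then take unions over the $\mathcal O(1/\gamma)$ values of $\beta$. The laminar family will not depend on $\beta$.

\paragraph{Shifted boxes.}
Let $\omega\in\{0,\frac13\}^d$, and let $\sigma$ be an integer power of $16$. An \emph{$\omega$-box of size $\sigma$} is a set
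\[
\sigma\bigl(m_0+\omega_0+[0,1)\bigr)\times\prod_{i=1}^{d-1}\sqrt{\sigma/d}\,\bigl(m_i+\omega_i+[0,1)\bigr),
\qquad m\in\mathbb Z^d .
\]
Since $\frac{16}3\equiv\frac43\equiv\frac13\pmod 1$, the $\omega$-boxes form a laminar family for each $\omega$. Let $\mathcal L^-$ consist of the singletons of $X$ and the intersections of $X^-$ with $0$-boxes.

We need two facts about a point $p\in\Pi_\alpha(o)$ with lead $h$.

\emph{Stability.} Move either $p$ or $o$ within a box of size at most $\gamma^4h$. The lead is then at least $(1-\gamma^4)h$. The transverse distance is at most $\sqrt{\alpha h}+\gamma^2\sqrt h\le(1+\gamma^{3/2})\sqrt{\alpha h}$. Since $(1+\gamma^{3/2})^2\le(1+\gamma)(1-\gamma^4)$, the new points satisfy $p\in\Pi_{(1+\gamma)\alpha}(o)$.

\emph{Common box.} For some $\omega$, one $\omega$-box of size at most $1024dh$ contains both $o$ and $p$. Indeed, choose the size $\sigma\in(64dh,1024dh]$. Then $h<\sigma/3$ and $\sqrt{\alpha h}<\frac13\sqrt{\sigma/d}$. So in each coordinate, $o$ and $p$ differ by less than a third of the side length. The two shifted grids in that coordinate are at least a third of the side length apart, so at most one of them separates the points. Choose $\omega_i$ to be the shift of a grid that does not.

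\paragraph{Construction.}
Ignore every apex $o$ for which $X^-\cap\Pi_\alpha(o)$ is empty. For the others, let $h(o)$ be the largest lead of a point of this set.

Call a box of size $\sigma$ \emph{active} if it contains an apex $o'$ with $\sigma\le\gamma^4h(o')$. For each $\omega$, consider the maximal active $\omega$-boxes. They are pairwise disjoint, and each apex lies in one of them. For every such box fix an apex $o'$ that makes it active, and a point of $X^-\cap\Pi_\alpha(o')$ with lead $h(o')$. Call this point the \emph{witness} of the box.

For $a\in X^-$, let $F(a)$ consist of $a$ and the witnesses of the maximal active boxes that contain $a$. There is at most one such box for each $\omega$, so $|F(a)|\le2^d+1$.

For an apex $o$, let $Q_\omega$ be the maximal active $\omega$-box containing $o$, and let $\sigma_\omega$ be its size. Every box that contains $o$ and has size at most $\gamma^4h(o)$ is active. Hence
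\begin{equation}\label{eq:reach}
h(o)<16\gamma^{-4}\sigma_\omega\qquad\text{for every }\omega .
\end{equation}
Let $\sigma'_\omega$ be the largest power of $16$ not exceeding $\gamma^4\sigma_\omega/(1024d)$. For each $\omega$, give $o$ the following options:
\begin{enumerate}[label=(\roman*)]
\item the singleton consisting of the witness of $Q_\omega$;
\item the set $X^-\cap B$, for every $0$-box $B$ of size $\sigma'_\omega$ that contains a point of $X^-\cap\Pi_\alpha(o)$ with lead at least $\sigma_\omega/(1024d)$.
\end{enumerate}

\paragraph{Verification.}
Property (P1) follows from stability. For (i), move the apex that makes $Q_\omega$ active to $o$. For (ii), move the point of the paraboloid within $B$.

For (P2), let $a\in X^-\cap\Pi_\alpha(o)$ have lead $h$. Take an $\omega$-box $Q$ of size at most $1024dh$ that contains $o$ and $a$. The boxes $Q$ and $Q_\omega$ both contain $o$, so they are nested. If $Q\subseteq Q_\omega$, then $a\in Q_\omega$, and the witness in (i) belongs to $F(a)$. Otherwise $\sigma_\omega\le1024dh$, and $a$ itself lies in an option of type (ii).

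To count the options, use \eqref{eq:reach}. The set $X^-\cap\Pi_\alpha(o)$ has extent $\mathcal O(\gamma^{-4}\sigma_\omega)$ in the first coordinate and $\mathcal O(\gamma^{-2}\sqrt{\sigma_\omega})$ in each of the others. In the grid of size $\sigma'_\omega$, it thus meets $\mathcal O(d\gamma^{-8})$ intervals in the first coordinate and $\mathcal O(d\gamma^{-4})$ in each of the others. Summing over $\omega$ and $\beta$ gives $(d/\gamma)^{\mathcal O(d)}$ options.

Finally, each maximal active $\omega$-box is, for some apex $o'$, the largest $\omega$-box of size at most $\gamma^4h(o')$ that contains $o'$. For each $\omega$ and $\beta$ there are at most $n$ such candidates, which gives the running time.
\end{proof}

\section{Existence of Patterns: Proof of Lemma~\ref{lem:patterns}}\label{app:patterns}

\begin{proof}
Let $(s,t)\in\cls$ be pinned, and write $\pi:=\pi_{st}$. Let $b$ be the first vertex of $\pi$ outside $X^-$, and let $a\in X^-$ be its predecessor. Let $a'$ be the last vertex of $\pi$ outside $X^+$, and let $b'\in X^+$ be its successor.

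\paragraph{Choosing a polygon.}
We choose a polygon $P$ whose vertices occur in order along $\pi$, so that its length is at most $(1+\eps)\ell$.
\begin{enumerate}
\item If $b\in X^+$, take $P=(s,a,b,t)$. Here $(a,b)\in E^*_\cls$.
\end{enumerate}
In the remaining cases $b\notin X^+$, so $b$ equals or precedes $a'$.
\begin{enumerate}[resume]
\item If $D^-(b)\le\gamma$, take $P=(s,b,b',t)$. We have $D^+(a')>\gamma$, since otherwise $b$ and $a'$ would be anchors. Hence $(a',b')\in E^*_\cls$.
\item If $D^-(b)>\gamma$ and $D^+(a')\le\gamma$, take $P=(s,a,a',t)$. Here $(a,b)\in E^*_\cls$.
\item If $D^-(b)>\gamma$ and $D^+(a')>\gamma$, take $P=(s,a,b,b',t)$. Both $(a,b)$ and $(a',b')$ belong to $E^*_\cls$.
\end{enumerate}
In every case, each link of $P$ other than the first and the last has height at least $\gamma L/2$. For the link from $b$ to $b'$ in Case~4, this uses $D^+(b)\ge D^+(a')-3\eps$, which follows from Lemma~\ref{lem:tube}(a). The first link in Case~2 and the last link in Case~3 have height at least $\gamma^6L/2$.

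\paragraph{Moving its vertices.}
If $a$ is the second vertex of $P$, then $\varphi_\theta(a-s)\le3\eps L$. Take the option $A$ given by Lemma~\ref{lem:options}, and replace $a$ by an arbitrary $z\in A$. If the second-to-last vertex of $P$ lies in $X^+$, replace it in the same way by an arbitrary point $w$ of an option $B$. In Cases~2--4 there is one more interior vertex. Replace it by the net point $q$ of its cell, which exists by Lemma~\ref{lem:tube}(a). This moves it by at most $\gamma^{10}L$.

To bound the displacement in a tip, let $x\in\{a,z\}$. Then $\varphi_\theta(x-s)\le4\eps L$ and $x\in X^-$, so
\[
|x-s|\le(\gamma^6+\gamma^{10}+4\eps)L\le2\gamma^6L .
\]
By Lemma~\ref{lem:phi}(a), $\|x-s\|_\theta^2\le(4\gamma^{12}+16\gamma^6)L^2\le25\gamma^6L^2$. Hence $\|z-a\|_\theta\le10\gamma^3L\le\gamma\cdot\gamma L/2$. The same estimate holds at the other tip.

Lemma~\ref{lem:tube}(b) therefore applies to all links, except those that join $s$ or $t$ to a vertex replaced through an option. On each of these at most two links, $\varphi_\theta$ increases by at most $5\gamma\eps L$, by \eqref{eq:option}. The new polygon has length at most $(1+(1+19\gamma)\eps)\ell$. Its first and last links each have length at most $2\gamma L$, by the display above or as in the proof of Lemma~\ref{lem:free}. So it is a certificate in the graph formed by its other links.

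\paragraph{The pattern.}
Since $z$ and $w$ were arbitrary, the four cases yield the respective patterns
\[
A\times B;\qquad \{q\}\times B;\qquad A\times\{q\};\qquad A\times\{q\}\ \text{ with }\ \{q\}\times B .
\]
The option $A$ meets $F^-(a)$. The option $B$ meets $F^+(b)$ in Case~1, and $F^+(b')$ in Cases~2 and~4. The edges of $E^*_\cls$ identified in each case now show that $S^*_\cls$ realizes the pattern.
\end{proof}

\section{Disjoint Charges for Refinements: Proof of Lemma~\ref{lem:claims}}\label{app:claims}

\begin{proof}
We define the sets in the order in which the pairs trigger. Let $(s,t)$ trigger, with frame $(L,\theta)$, and let $H$ be the graph just before its patch is added. Parametrize $\pi:=\pi_{st}$ by arclength on $[0,|\pi|]$. Lemmas~\ref{lem:phi}(a) and~\ref{lem:tube}(a) give
\[
\int_0^{|\pi|}|\pi'(r)-\theta|^2\,dr\le3\eps\ell .
\]
Call $\pi(r)$ \emph{steady} for $(s,t)$ if it is not a vertex and
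\begin{equation}\label{eq:steady}
\int_I|\pi'-\theta|^2\le\frac\eps\gamma\,|I|
\qquad\text{for every interval $I\subseteq[0,|\pi|]$ containing $r$.}
\end{equation}
The Hardy--Littlewood inequality on the line states the following: for $g\ge0$, the intervals on which the average of $g$ exceeds $\mu$ cover a set of measure at most $2\mu^{-1}\int g$. So the points that are not steady have total length at most $6\gamma\ell$.

Let $Z_{st}$ be the set of steady points that lie in none of the earlier sets. Suppose, for a contradiction, that its length is less than $\gamma\ell$. Call a steady point \emph{old} if it lies in an earlier set. Then all of $\pi$, except for length at most $7\gamma\ell$, consists of old points. We will construct a certificate for $(s,t)$ in $H$, contrary to Lemma~\ref{lem:stretch}.

\paragraph{The patch at an old point.}
Let $x$ be old. It lies in the set of an earlier triggering pair, whose frame we denote by $(L_x,\theta_x)$ and whose patch $H_x$ is contained in $H$. We have $L_x\le L$. The edge of $\pi$ through $x$ also belongs to the path of that pair, so its length is at most $3L_x$.

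The point $x$ is steady for both pairs. Applying \eqref{eq:steady} to short intervals shows that $\theta_x$ is within $2\sqrt{\eps/\gamma}$ of $\theta$ or of $-\theta$. By Lemma~\ref{lem:phi}(d), each of the two tube norms is at most $\gamma^{-1}$ times the other. Also, $x$ is within $7L_x$ of the reference point $s_0$ of the earlier class, in the norm $\|\cdot\|_{\theta_x}$. Since $\gamma^{-4}+7\le\gamma^{-5}$, we conclude that
\begin{equation}\label{eq:reuse}
p\in X,\ \|p-x\|_\theta\le\gamma^{-3}L_x
\quad\Longrightarrow\quad
\|p'-p\|_\theta\le\gamma^9L_x\ \text{ for some vertex $p'$ of $H_x$.}
\end{equation}

\paragraph{One large patch.}
Suppose that some old point has $L_x\ge\gamma^2L$. The pair $(s,t)$ is free, and by Lemma~\ref{lem:tube}(a) its anchors are within $12L\le\gamma^{-3}L_x$ of $x$ in the norm $\|\cdot\|_\theta$. Then \eqref{eq:reuse} and Lemma~\ref{lem:free} give a certificate. From now on, assume that $L_x<\gamma^2L$ for every old point.

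\paragraph{Covering by small patches.}
\emph{Mark} each edge of $\pi$ that contains an old point. The unmarked edges have total length at most $7\gamma\ell$. On each marked edge $e$ choose an old point $x_e=\pi(r_e)$, write $L_e:=L_{x_e}$, and put
\[
J_e:=[\,r_e-L_e/\gamma,\ r_e+L_e/\gamma\,].
\]
We identify edges with their parameter intervals. Since $|e|\le3L_e$, we have $e\subseteq J_e$.

Keep only the inclusion-maximal intervals, and among these choose a minimal subfamily $J_1,\dots,J_m$ with the same union, ordered from left to right. Write $r_i,x_i,L_i$ for the associated data. By minimality no point lies in three of the $J_i$. Their union has length at most $|\pi|+2\gamma L\le1.1\,\ell$, so
\begin{equation}\label{eq:sumL}
\sum_iL_i=\frac\gamma2\sum_i|J_i|\le1.1\,\gamma\ell .
\end{equation}
Moreover,
\begin{equation}\label{eq:short}
\text{every marked edge $e$ that meets $J_i$ has length at most $9L_i$.}
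\end{equation}
Indeed, if $L_e>3L_i$, then every point of $J_i$ is within $3L_e+2L_i/\gamma<L_e/\gamma$ of $r_e$, which contradicts the maximality of $J_i$.

Put $I_i:=(J_i\setminus J_{i-1})\cap[0,|\pi|]$, with $J_0:=\emptyset$. These intervals are disjoint, and they cover all marked edges. Remove length $L_i$ from each end of $I_i$, and call the possibly empty remainder $I_i'$. \emph{Retain} the index $i$ if $I'_i$ contains two vertices of $\pi$ whose parameters differ by at least $L_i$. In that case, let $p_i$ and $q_i$ be the first and last vertices in $I'_i$, and \emph{select} the subpath between them.

The marked length in $I_i$ that is not selected is at most $21L_i$. The removed ends account for $2L_i$. At most two edges straddle the ends of $I'_i$, and by \eqref{eq:short} they account for $18L_i$. If $i$ is not retained, the edges inside $I'_i$ account for $L_i$. By \eqref{eq:sumL}, the total length of $\pi$ that is not selected is at most
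\begin{equation}\label{eq:uncovered}
7\gamma\ell+21\cdot1.1\,\gamma\ell\le31\gamma\ell .
\end{equation}

\paragraph{Joining the patches.}
Let $P$ be the polygon that starts at $s$, visits $p_i$ and $q_i$ for the retained indices in order, and ends at $t$. It is inscribed in $\pi$, so its length is at most $(1+\eps)\ell$.

Consider a link of $P$ with an endpoint $p_i$ or $q_i$, and let $k$ be the length of the subpath of $\pi$ that it spans. Then $k\ge L_i$, by the retention rule or by the removal of the ends. The endpoint has its parameter in $J_i$. Hence the smallest interval containing the subpath and $r_i$ has length at most $k+L_i/\gamma\le2k/\gamma$. By \eqref{eq:steady} at $r_i$, the height of the link is
\begin{equation}\label{eq:height}
k-\frac12\int_{\text{subpath}}|\pi'-\theta|^2\ \ge\ k\,(1-\eps/\gamma^2)\ \ge\ L_i/2 .
\end{equation}

Next, \eqref{eq:steady} and the Cauchy--Schwarz inequality give $\|\pi(r)-x_i\|_\theta\le\sqrt{1+1/\gamma}\,|r-r_i|$ for all $r$. So $p_i$ and $q_i$ are within $\gamma^{-3}L_i$ of $x_i$ in the norm $\|\cdot\|_\theta$. By \eqref{eq:reuse}, we may replace them by vertices $p'_i$ and $q'_i$ of the patch $H_{x_i}$, moving each by at most $\gamma^9L_i$. By \eqref{eq:height} these two vertices are distinct, so $p'_iq'_i$ is an edge of $H$.

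By \eqref{eq:height} again, Lemma~\ref{lem:tube}(b) applies to all links of $P$. The new polygon therefore has length at most $(1+(1+9\gamma)\eps)\ell$. By \eqref{eq:sumL} and \eqref{eq:uncovered}, its links outside $H$ have total length at most
\[
31\gamma\ell+2\gamma^9\sum_iL_i\le32\gamma\ell .
\]
It is a certificate for $(s,t)$ in $H$. This contradiction shows that $Z_{st}$ has length at least $\gamma\ell$.
\end{proof}

\end{document}
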